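# Quasi-periodic motions with more frequencies than degrees of freedom

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Moser [M] and Herman [H1] found the following restriction on quasi-periodic motions, now known as Herman's lemma (see [S]). Let $H$ be a Hamiltonian on a $2n$-dimensional manifold with an exact symplectic form $\omega$, and let $\varphi_H^t$ be its flow. Suppose that a smooth embedding $e$ of $\mathbb T^k=\mathbb R^k/\mathbb Z^k$ satisfies
$$\varphi_H^t(e(x))=e(x+t\nu)\qquad (x\in\mathbb T^k,\ t\in\mathbb R),\tag{1}$$
where the components of $\nu$ are rationally independent. Then $e^*\omega$ is translation invariant and exact, so it vanishes, and hence $k\le n$. Exactness is needed here [H2].

Quasi-periodicity in the sense of Bohl and Bohr involves no derivatives. A solution is *quasi-periodic* if it is the restriction of a continuous function on a torus to a dense line. Dividing the torus by the periods of this function gives a continuous injective map $e$ which satisfies (1). We call such a map a *quasi-periodic $k$-torus*. Its image is the closure of the orbit, and $k$ is the number of independent frequencies of the solution.

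The problem is whether a solution of a Hamiltonian system with $n$ degrees of freedom can have more than $n$ independent frequencies. To our knowledge this has remained undecided, even for a single orbit. Cartwright's theorem on almost periodic solutions of autonomous equations [C] gives only $k\le 2n-1$. The method of Anosov and Katok ([A-K], and [K] in the Hamiltonian setting) produces smooth systems which are measurably isomorphic to translations of tori of large dimension. However, a measurable isomorphism does not make any orbit quasi-periodic.

We show that the bound $k\le n$ is false. It fails for analytic Hamiltonians, and it can fail for almost every orbit. Write $T^*\mathbb T^n=\mathbb T^n\times\mathbb R^n$, with coordinates $(\theta,r)$. A real function on this space is *entire* if it extends holomorphically to $(\mathbb C/\mathbb Z)^n\times\mathbb C^n$. In Section 4 we prove:

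**Theorem A:** *Let $n\ge 6$ and $k=2n-5$. There are an entire Hamiltonian $H$ on $T^*\mathbb T^n$ and a vector $\nu\in\mathbb R^k$ with rationally independent components such that Lebesgue almost every point lies on a quasi-periodic $k$-torus with frequency vector $\nu$. These tori are Hölder continuous with every exponent $\beta<1/2$. On a given compact subset of the complex phase space, $H$ can be chosen arbitrarily close to any given linear function of $r$.*

In action-angle coordinates the construction gives:

**Corollary:** *For $n\ge6$ the harmonic oscillator $\pi\sum(x_i^2+y_i^2)$ on $\mathbb R^{2n}$ has arbitrarily $C^\infty$-small compactly supported perturbations for which the quasi-periodic orbits with $2n-5$ independent frequencies fill a set of positive measure.*

The number $2n-5$ is optimal up to an additive constant, and the tori are necessarily rough. Namely, in Section 5 we show:

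**Theorem B:** *Let $e$ be a quasi-periodic $k$-torus of a smooth Hamiltonian on an exact symplectic manifold of dimension $2n\ge4$. Then $k\le 2n-2$. If $e$ is Hölder continuous with an exponent $\beta>\frac{n+1}{n+2}$, then $k\le n$.*

We do not decide the cases $n=3,4,5$, the dimensions $2n-4\le k\le 2n-2$, or the remaining Hölder exponents. Our frequency vectors come from rapid rational approximation, and we make no claim about Diophantine ones.

Theorem A is proved by successive conjugations, as in [A-K] and [K]. The maps by which we would like to conjugate preserve volume but are not symplectic. In Section 2 we show that, after multiplying the phase space by a plane, such maps can be approximated by Hamiltonian diffeomorphisms, uniformly on most slices of codimension two. The missing symplectic area is supplied by fast rotation in small discs of the plane. This device goes back to Nash [N], and it was used for single symplectic submanifolds by Gromov [G1] and by Buhovsky and Opshtein [B-O]. Here we apply it to almost all slices at once. The passage to entire maps by means of shears follows [A-L], [B-T] and [B]. The second part of Theorem B adapts Gromov's non-embedding argument for the Heisenberg group [G2], in the form given in [H-M-S].

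We use the following conventions. The symplectic form on $T^*\mathbb T^n$ is $\sum dr_i\wedge d\theta_i$, and the Hamiltonian vector field is defined by $\iota_{X_H}\omega=-dH$. A symplectomorphism is *entire* if it and its inverse extend holomorphically to the complex phase space. Lebesgue measure is denoted by $|\cdot|$.

Distances and Hölder norms $\|\cdot\|_\beta$ (supremum norm plus seminorm) are taken with respect to fixed embeddings of the target manifolds into euclidean spaces. Precomposition with an $L$-Lipschitz map multiplies $\|\cdot\|_\beta$ by at most $\max(1,L)$. We also use the following fact.

$(*)$ Let $\Phi$ be a smooth map, and let $f$ range over a $C^1$-bounded family of maps with values in a compact subset of the domain of $\Phi$. Then $\|\Phi\circ f'-\Phi\circ f\|_\beta\to0$ as $\|f'-f\|_\beta\to0$, uniformly in $f$.

Indeed, after extending $\Phi$ to a euclidean neighborhood, the difference equals $\big(\int_0^1D\Phi(f+t(f'-f))\,dt\big)(f'-f)$.

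## 2. Hamiltonian approximation of volume preserving maps

Let $b\ge3$ be odd and let
$$Y=\mathbb T\times\mathbb R^b=T^*\mathbb T\times\mathbb R^{b-1}.$$
We write its points as $x=(\theta,\zeta)$ with $\zeta=(r,\zeta')$. The symplectic form $\omega$ is the sum of $dr\wedge d\theta$ and the standard form on $\mathbb R^{b-1}$.

Fix an integer $q\ge1$. A function or vector field is called *periodic* if it is invariant under $\theta\mapsto\theta+1/q$. Let $\mathcal G$ be the group generated by the flows of compactly supported periodic Hamiltonians on $Y\times\mathbb R^2$.

We call a diffeomorphism $\varphi$ of $Y$ *approximable* if the following holds. For all $\beta<1/2$ and $\epsilon>0$, every set $K=\mathbb T\times(\text{closed ball})\subset Y$ and every closed disc $D\subset\mathbb R^2$, there are $G\in\mathcal G$ and a compact set $D'\subset D$ such that $|D\setminus D'|<\epsilon$ and
$$\|G(\cdot,w)-(\varphi(\cdot),w)\|_\beta<\epsilon\quad\text{on }K\qquad\text{for all }w\in D'.$$
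Nothing is required of $G$ on the other slices.

**Lemma 2.1:** *Compositions of approximable diffeomorphisms are approximable. So is every diffeomorphism which is a limit of approximable ones in $C^1$ on compact sets.*

*Proof:* The second statement is immediate. Let $\varphi_1,\varphi_2$ be approximable. First choose $G_2,D_2'$ for $\varphi_2$, on a compact set containing $\varphi_1(K)$. We can arrange that $G_2(\varphi_1(\cdot),w)$ is $\epsilon/2$-close to $(\varphi_2\varphi_1(\cdot),w)$ for $w\in D_2'$.

With $G_2$ fixed, $(*)$ allows us to choose $G_1,D_1'$ for $\varphi_1$ so that $G_2G_1(\cdot,w)$ is $\epsilon/2$-close to $G_2(\varphi_1(\cdot),w)$ for $w\in D_1'$. We may assume $|D\setminus D_i'|<\epsilon/2$. Now take $G=G_2G_1$ and $D'=D_1'\cap D_2'$. **q.e.d.**

The next lemma is the main step.

**Lemma 2.2:** *Let $a,g$ be smooth periodic functions on $Y$ which Poisson commute and have complete Hamiltonian flows. Then the time-one map*
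$$\varphi(x)=\varphi_g^{-a(x)}(x)$$
*of the vector field $-aX_g$ is approximable.*

*Proof:* Let $K,D,\beta,\epsilon$ be given, and let $\eta>0$ be small. Choose a closed arc $J\subset\mathbb T$ of length $1-\eta$ and a smooth function $\sigma:\mathbb T\to[-1,1]$ with $\sigma'=1$ near $J$. Put $c=\max_K|a|$. Let $L>2c+2$ be large, and let $\chi$ be a smooth function with support in $(0,L)$ which equals $1$ near $[1,L-1]$.

Consider a disc $\Delta\subset\mathbb R^2=\mathbb C$ with center $w_0$ and small radius $\rho$. Put $N=L/\pi\rho^2$ and introduce coordinates $(u,v)\in(0,L)\times\mathbb T$ by
$$w=w_0+\rho\sqrt{u/L}\;e^{2\pi iv}.$$
The area form is $N^{-1}du\wedge dv$. Thus Hamilton's equations in these coordinates are $\dot u=-N\partial_vH$ and $\dot v=N\partial_uH$. Define
$$H_1=N^{-1}\chi(u)\,\sigma(Nu)\,g(x),\qquad H_2=N^{-1}\chi(u)\,\sigma\big(v-Ng(x)\big)\,a(x).$$
Extended by zero, these are smooth periodic functions on $Y\times\mathbb R^2$.

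Call $w=(u,v)$ *good* if
$$u\in[1+c,L-1-c],\qquad Nu\in J \pmod 1,\qquad v\in J.$$
The good points form a compact set. If $L$ is large enough, depending only on $c$ and $\eta$, then for every $N\ge1$ this set has area at least $(1-3\eta)|\Delta|$. Fix such an $L$.

Let $x\in K$ and let $(u,v)$ be good. The flow of $H_1$ preserves $u$ and $g$. Along the orbit of $(x,u,v)$ it is given by
$$\dot x=N^{-1}\sigma(Nu)X_g,\qquad \dot v=Ng.$$
It also preserves $a$, since $\{a,g\}=0$. At time one, the function $v-Ng$ therefore equals the initial value of $v$, which lies in $J$.

Wherever $u\in[1,L-1]$ and $v-Ng\in J$, the equations of $H_2$ are
$$\dot x=N^{-1}\sigma(v-Ng)X_a-aX_g,\qquad \dot u=-a,\qquad\dot v=0.$$
They preserve $a$, $g$ and $v$, so our point stays in this region up to time one. The flows of $a$ and $g$ commute, and we obtain
$$\varphi_{H_2}^1\varphi_{H_1}^1(x,u,v)=\Big(\varphi_a^{\sigma(v)/N}\varphi_g^{\sigma(Nu)/N}\varphi(x),\ u-a(x),\ v+Ng(x)\Big).\tag{2}$$

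Regard (2) as a function of $x\in K$. Its $Y$-component differs from $\varphi$ by $O(1/N)$ in $C^1$. Its $\mathbb R^2$-component is
$$w_0+\rho\sqrt{(u-a(x))/L}\;e^{2\pi i(v+Ng(x))}.$$
This stays within $2\rho$ of $w$ and has Lipschitz constant $O(\rho N)=O(1/\rho)$. Its $\beta$-Hölder seminorm is therefore $O(\rho^{1-\beta}\rho^{-\beta})=O(\rho^{1-2\beta})$. The constants depend only on $a,g,K,L$. As $\beta<1/2$, the required estimate holds at all good points once $\rho$ is small enough.

Now choose finitely many disjoint closed discs $\Delta\subset D$ of such small radii which cover $D$ up to area $\eta$. Add up the corresponding functions $H_1$, and likewise the functions $H_2$. Multiply both sums by a compactly supported periodic function on $Y$ which equals $1$ near the projections of all orbit segments used above. The composition of the two time-one maps lies in $\mathcal G$. The union $D'$ of the good sets satisfies $|D\setminus D'|\le\eta+3\eta|D|$, which is less than $\epsilon$ for small $\eta$. **q.e.d.**

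We shall use the Lie–Trotter formula in the following standard form.

$(**)$ Let $\mathcal V$ be a set of complete smooth vector fields. Let $Z_t$, $0\le t\le1$, be a smooth compactly supported time dependent vector field. Suppose that each $Z_t$ is a limit, in $C^\infty$ on compact sets, of linear combinations of elements of $\mathcal V$. Then the time-one map of $Z_t$ is a limit, in $C^1$ on compact sets, of compositions of flow maps of elements of $\mathcal V$.

To see this, freeze $Z_t$ on short time intervals and replace each frozen field by a nearby linear combination $V_1+\dots+V_m$. The time-$t$ map of this sum is the limit of $(\exp(tV_1/j)\cdots\exp(tV_m/j))^j$ as $j\to\infty$, in $C^1$ on compact subsets of its domain.

**Proposition 2.3:** *Let $Z_t$ be a smooth compactly supported periodic time dependent vector field on $Y$ which is tangent to the slices $\{\theta\}\times\mathbb R^b$ and divergence free. Then its time-one map is approximable.*

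*Proof:* Let $\mathcal V$ consist of the vector fields $aV$, where $V\in\mathbb R^b$ is constant and
$$a(\theta,\zeta)=c(\theta)\cos(\kappa\cdot\zeta+\gamma),\qquad\kappa\cdot V=0.$$
Here $\gamma\in\mathbb R$, and $c$ is a smooth periodic function which vanishes on some open interval.

We have $\iota_V\omega=V_r\,d\theta+d\Lambda$, where $V_r$ is the $r$-component of $V$ and $\Lambda$ is a linear function of $\zeta'$. Since $c$ vanishes on an interval, there is a periodic real function $\vartheta(\theta)$ with $\vartheta'=1$ near the support of $c$. Put $g=V_r\vartheta+\Lambda$. Then $X_g=-V$ near the support of $a$. Hence $\{a,g\}=0$ and $aV=-aX_g$. The fields $X_a$ and $X_g$ are bounded, and therefore complete. By Lemma 2.2, all flow maps of $aV$ are approximable.

It remains to check the hypothesis of $(**)$. Fix $t$. Using a periodic partition of unity in $\theta$, we may assume that $Z_t$ vanishes for $\theta$ in some interval. Take an arbitrarily large cube in $\mathbb R^b$ whose interior contains the support of $Z_t$ for every $\theta$. On this cube the Fourier series
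$$Z_t=\sum_\kappa\big(\cos(\kappa\cdot\zeta)A_\kappa(\theta)+\sin(\kappa\cdot\zeta)B_\kappa(\theta)\big)$$
converges in $C^\infty$. Since $Z_t$ is divergence free, $A_\kappa(\theta)$ and $B_\kappa(\theta)$ lie in $\kappa^\perp$. Expanding them in a basis of $\kappa^\perp$ shows that the partial sums lie in the span of $\mathcal V$. The proposition follows from $(**)$ and Lemma 2.1. **q.e.d.**

We also need an equivariant form of the approximation by shears in [B-T]. Let $R_t$ be the rotation $\theta_1\mapsto\theta_1+t$ of $T^*\mathbb T^m$.

**Lemma 2.4:** *Every flow map of a compactly supported $R_{1/q}$-invariant Hamiltonian on $T^*\mathbb T^m$ is a limit, in $C^1$ on compact sets, of entire symplectomorphisms which commute with $R_{1/q}$.*

*Proof:* Consider the Hamiltonians $W(r+\nabla U(\theta))$, where $W$ is a real polynomial and $U$ is an $R_{1/q}$-invariant real trigonometric polynomial. The map $(\theta,r)\mapsto(\theta,r+\nabla U(\theta))$ conjugates the flow of such a Hamiltonian to $(\theta,r)\mapsto(\theta+t\nabla W(r),r)$. So its flow maps are entire and commute with $R_{1/q}$.

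The closed linear span of these Hamiltonians contains every polynomial $W(r)$, and also
$$\frac{d}{d\epsilon}\Big|_{\epsilon=0}W(r+\epsilon\nabla U)=\nabla W\cdot\nabla U.$$
Take $U=\cos(2\pi\kappa\cdot\theta+\gamma)$ with $0\neq\kappa\in q\mathbb Z\times\mathbb Z^{m-1}$. Every polynomial has the form $\kappa\cdot\nabla W$. Hence the closed span contains all products of polynomials in $r$ with invariant trigonometric polynomials, and therefore all smooth invariant functions. Now apply $(**)$. **q.e.d.**

## 3. Twisting a family of tori

We first fill $\mathbb R^b$ by tori of codimension two, in such a way that loops of translations of these tori can be contracted in the ambient space. The use of $\pi_1SO(c)=\mathbb Z/2$ below is familiar from the problem of extending automorphisms of unknotted tori (compare [D-L-W-Y]). Put $s=b-2$.

**Lemma 3.1:** *There is a volume preserving diffeomorphism $\iota$ of $\mathbb T^s\times\mathbb R^2$ onto an open subset of full measure in $\mathbb R^b$ with the following property. For every compact $C\subset\mathbb R^2$ and every $\ell\in2\mathbb Z^s$ there is a smooth family $\psi_{\theta,t}$ $(\theta\in\mathbb T,\ t\in[0,1])$ of volume preserving diffeomorphisms of $\mathbb R^b$, supported in a common compact set, such that $\psi_{\theta,0}=\mathrm{id}$ and*
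$$\psi_{\theta,1}(\iota(y,z))=\iota(y+\theta\ell,z)\qquad(y\in\mathbb T^s,\ z\in C).$$

*Proof:* For $c\ge3$ define $p_c:\mathbb T\times\mathbb R^{c-1}\to\mathbb C\times\mathbb R^{c-2}=\mathbb R^c$ by
$$p_c(y,z)=\big(\pi^{-1/2}e^{z_1/2}e^{2\pi iy},\ e^{-z_1}z_2,\ z_3,\dots,z_{c-1}\big).$$
This is a volume preserving diffeomorphism onto the complement of $\{0\}\times\mathbb R^{c-2}$. Let $\iota_0=\mathrm{id}$, and for $1\le j\le s$ define $\iota_j:\mathbb T^j\times\mathbb R^{b-j}\to\mathbb R^b$ by
$$\iota_j(y_1,\dots,y_j,z)=\iota_{j-1}\big(y_1,\dots,y_{j-1},p_{b-j+1}(y_j,z)\big).$$
We take $\iota=\iota_s$.

For fixed $C$, the vectors $\ell$ for which a family $\psi$ exists form a group. So we may assume that $\ell$ is twice the $j$-th basis vector. Use the coordinates $(y',\zeta)\in\mathbb T^{j-1}\times\mathbb R^c$ given by $\iota_{j-1}$, where $c=b-j+1\ge3$. In these coordinates, translation by $\theta\ell$ is rotation of the first two components of $\zeta$ through the angle $4\pi\theta$.

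This loop is contractible in $SO(c)$. Let $O_{\theta,t}$ be a smooth homotopy which is the identity for $t=0$ and this loop for $t=1$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, compactly supported, and equal to $1$ on a sufficiently long interval starting at $0$. Put
$$\psi_{\theta,t}(y',\zeta)=\big(y',O_{\theta,\,t\chi(|\zeta|)}\zeta\big).$$
These diffeomorphisms rotate each sphere $|\zeta|=\mathrm{const}$, so they preserve volume. They have a common compact support in $\mathbb T^{j-1}\times\mathbb R^c$ and extend by the identity to $\mathbb R^b$. **q.e.d.**

From now on $b=k=2n-5$, so that $k=s+2$. Let $P=T^*\mathbb T^{n-1}$. Remove the hypersurfaces $\theta_i=0$ for $i\ge2$, and identify each factor $T^*(0,1)$ symplectically with $\mathbb R^2$. In this way $Y\times\mathbb R^2$ becomes an open subset of full measure in $P$, with $\theta=\theta_1$ and $r=r_1$. For $\xi=(z,w)\in\mathbb R^2\times\mathbb R^2$ define
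$$e_\xi:\mathbb T\times\mathbb T^s\to P,\qquad e_\xi(\theta,y)=(\theta,\iota(y,z),w).$$

Write $M=T^*\mathbb T^n=T^*\mathbb T\times P$, with coordinates $(\tau,E,p)$, and put $\bar M=\mathbb T\times P$. We call an entire symplectomorphism of $M$ *fibred* if it preserves $\tau$ and commutes with the translations in $E$. A fibred map induces a measure preserving diffeomorphism of $\bar M$, denoted by the same letter. Likewise, if $H-E$ is independent of $E$, then $X_H$ projects to a vector field on $\bar M$.

Define
$$f_\xi:\mathbb T^k\to\bar M,\qquad f_\xi(\tau,\theta,y)=(\tau,e_\xi(\theta,y)).$$
The map $(x,\xi)\mapsto f_\xi(x)$ is a measure preserving diffeomorphism of $\mathbb T^k\times\mathbb R^4$ onto an open subset of full measure in $\bar M$. The projected flow of
$$L_\alpha=E+\alpha r_1$$
acts on every torus $f_\xi$ as translation by $t(1,\alpha,0)$.

**Proposition 3.2:** *Let $q\alpha\in\mathbb Z$ and $\ell\in2q\mathbb Z^s$, and let $A$ be the automorphism*
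$$A(\tau,\theta,y)=\big(\tau,\theta,y+(\theta-\alpha\tau)\ell\big)$$
*of $\mathbb T^k$. Let $Q\subset\mathbb R^4$ be a product of two closed discs, and let $\beta<1/2$ and $\epsilon>0$. Then there are a fibred map $g$ with $L_\alpha\circ g=L_\alpha$ and a compact set $Q'\subset Q$ with $|Q\setminus Q'|<\epsilon$ such that*
$$\|g\circ f_\xi\circ A^{-1}-f_\xi\|_\beta<\epsilon\qquad\text{for all }\xi\in Q'.$$

*Proof:* Write $Q=C\times D$ and apply Lemma 3.1 to $C$ and $\ell/q$. The isotopy $(\theta,\zeta)\mapsto(\theta,\psi_{q\theta,t}(\zeta))$ of $Y$ is generated by a vector field as in Proposition 2.3. So its end point $\varphi$ is approximable. For $\xi\in Q$ we have
$$(\varphi\times\mathrm{id})\circ e_\xi=e_\xi\circ T,\qquad\text{where } T(\theta,y)=(\theta,y+\theta\ell).$$
The elements of $\mathcal G$ extend by the identity to $P$, and Lemma 2.4 applies to their generators. Hence for every $\epsilon'>0$ there are an entire symplectomorphism $\Gamma$ of $P$ commuting with $R_{1/q}$ and a compact set $Q'=C\times D'$ with $|Q\setminus Q'|<\epsilon'$ such that
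$$\|\Gamma\circ e_\xi-e_\xi\circ T\|_\beta<\epsilon'\qquad(\xi\in Q').\tag{3}$$

Define
$$g(\tau,E,p)=\big(\tau,\ E+\alpha r_1(p)-\alpha r_1(p'),\ p'\big),\qquad p'=R_{\alpha\tau}\Gamma R_{-\alpha\tau}\,p.$$
This is well defined for $\tau\in\mathbb T$ because $\Gamma$ commutes with $R_\alpha$. On the $q$-fold cover $\tau\in\mathbb R/q\mathbb Z$, it is the conjugate of $\mathrm{id}\times\Gamma$ by the symplectomorphism
$$(\tau,E,p)\mapsto(\tau,E-\alpha r_1(p),R_{\alpha\tau}p).$$
Thus $g$ is a fibred entire symplectomorphism, and it preserves $L_\alpha$. On $\bar M$ we have
$$g\circ f_\xi(\tau,\theta,y)=\big(\tau,R_{\alpha\tau}(\Gamma\circ e_\xi)(\theta-\alpha\tau,y)\big),$$
$$f_\xi\circ A(\tau,\theta,y)=\big(\tau,R_{\alpha\tau}(e_\xi\circ T)(\theta-\alpha\tau,y)\big).$$
For small $\epsilon'$ the assertion follows from (3) and $(*)$, applied on the $q$-fold cover. **q.e.d.**

## 4. Construction of the Hamiltonian

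We now prove Theorem A. Real multiples of primitive integer vectors are dense in $\mathbb R^n$. After a coordinate change induced by $GL(n,\mathbb Z)$ and a rescaling of time, we may therefore assume that the linear function to be approximated is $L_0=E$.

Let $\delta>0$ be the admissible error. Let $K_1\subset K_2\subset\cdots$ be a compact exhaustion of the complex phase space such that $K_1$ contains the given compact set. Let $C_1\subset C_2\subset\cdots$ be a compact exhaustion of $\bar M$, and let $\beta_j<1/2$ increase to $1/2$. Enumerate as $c_1,c_2,\dots$ the vectors in $\mathbb Z^k$ which are not multiples of $(1,0,\dots,0)$.

We shall choose fibred maps $h_j$, rational numbers $\alpha_j$ and automorphisms $B_j$ of $\mathbb T^k$, starting with $h_0=\mathrm{id}$, $\alpha_0=0$ and $B_0=\mathrm{id}$. Put
$$H_j=L_{\alpha_j}\circ h_j^{-1},\qquad F_j(x,\xi)=h_jf_\xi(B_j^{-1}x),\qquad\nu_j=B_j(1,\alpha_j,0).$$
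Then $F_j$ is a measure preserving diffeomorphism of $\mathbb T^k\times\mathbb R^4$ onto an open subset of full measure in $\bar M$. The function $H_j-E$ is independent of $E$, and the curves
$$t\mapsto F_j(x+t\nu_j,\xi)\tag{4}$$
are orbits of the projected flow of $H_j$.

Let $\epsilon_0=1$ and $Q_0=\emptyset$, and let $U_0$ be a closed ball centered at $\nu_0$. Step $j\ge1$ consists of four choices.

**1)** Choose a product of two closed discs $Q_j$ which contains $Q_{j-1}$ and the ball of radius $j$ about $0$, and which is so large that
$$|C_j\setminus F_{j-1}(\mathbb T^k\times Q_j)|<2^{-j}.\tag{5}$$

**2)** Let $d_j>0$ be the minimum of $|F_{j-1}(x,\xi)-F_{j-1}(x',\xi)|$ over all $\xi\in Q_j$ and all $x,x'$ at distance at least $1/(2j)$. Choose
$$0<\epsilon_j<\min(\epsilon_{j-1}/2,\ d_j/8).$$

**3)** Let $q$ be the denominator of $\alpha_{j-1}$. Choose $\ell_j\in2q\mathbb Z^s$ such that
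$$v_j=(0,1,\ell_1+\dots+\ell_j)$$
satisfies $c_j\cdot v_j\ne0$. This is automatic if the last $s$ components of $c_j$ vanish. Otherwise it excludes only an affine hyperplane of vectors $\ell_j$.

Apply Proposition 3.2 to $\alpha_{j-1},\ell_j,Q_j,\beta_j$. With the resulting $A_j,g_j,Q_j'$, put $h_j=h_{j-1}g_j$ and $B_j=B_{j-1}A_j$. Then
$$F_j(\cdot,\xi)=h_{j-1}\circ(g_jf_\xi A_j^{-1})\circ B_{j-1}^{-1}.$$
By $(*)$ we can arrange that $|Q_j\setminus Q_j'|<2^{-j}$ and
$$\|F_j(\cdot,\xi)-F_{j-1}(\cdot,\xi)\|_{\beta_j}<\epsilon_j\qquad(\xi\in Q_j').\tag{6}$$

**4)** The map $g_j$ preserves $L_{\alpha_{j-1}}$, the matrix $A_j$ fixes $(1,\alpha_{j-1},0)$, and $B_j(0,1,0)=v_j$. For any choice of $\alpha_j$ we therefore have
$$H_j-H_{j-1}=(\alpha_j-\alpha_{j-1})\,r_1\circ h_j^{-1},\qquad\nu_j-\nu_{j-1}=(\alpha_j-\alpha_{j-1})\,v_j.$$
Choose a rational $\alpha_j$ so close to $\alpha_{j-1}$ that $|H_j-H_{j-1}|<2^{-j}\delta$ on $K_j$ and that $\nu_j$ lies in the interior of $U_{j-1}$. By avoiding one value of $\alpha_j$ we also obtain $c_j\cdot\nu_j\ne0$. Finally, choose a closed ball $U_j\subset U_{j-1}$ centered at $\nu_j$, of radius at most $2^{-j}$, which does not meet $c_j^\perp$.

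This completes the induction. The functions $H_j$ converge locally uniformly on the complex phase space to an entire Hamiltonian $H$. We have $|H-E|\le\delta$ on $K_1$, and $H-E$ is independent of $E$.

The vectors $\nu_j$ converge to a vector $\nu\in\bigcap U_j$ whose first component is $1$. Since $c_j\cdot\nu\ne0$ for all $j$, the components of $\nu$ are rationally independent.

Let $S_j=\bigcap_{i\ge j}Q_i'$. These compact sets increase, and $|Q_j\setminus S_j|\le2^{1-j}$. Hence $S=\bigcup S_j$ has full measure in $\mathbb R^4$. By (6), the maps $F_i$ converge on $\mathbb T^k\times S$ to a map $F$. The convergence is uniform on each $\mathbb T^k\times S_j$, and
$$|F-F_{j-1}|\le2\epsilon_j\quad\text{on }\mathbb T^k\times S_j.\tag{7}$$

**Lemma 4.1:** *For every $\xi\in S$ the map $F(\cdot,\xi)$ is injective and Hölder continuous with every exponent $\beta<1/2$. Its lift to any level set of $H$ is a quasi-periodic $k$-torus with frequency vector $\nu$.*

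*Proof:* By (6), the sequence $F_j(\cdot,\xi)$ is Cauchy in every norm $\|\cdot\|_\beta$ with $\beta<1/2$. Given $x\ne x'$, choose $j$ so large that $\xi\in S_j$ and that the distance of $x$ and $x'$ is at least $1/(2j)$. Then (7) gives
$$|F(x,\xi)-F(x',\xi)|\ge d_j-4\epsilon_j>0.$$

The projected vector fields of the $H_j$ converge locally uniformly to that of $H$. The curves (4) converge locally uniformly to $t\mapsto F(x+t\nu,\xi)$, which is therefore an orbit of the projected flow of $H$. Since $H-E$ is independent of $E$, every level set of $H$ is the graph of a smooth function on $\bar M$. The projection conjugates the flow on this level set to the projected flow. **q.e.d.**

The phase space has infinite volume, so we still have to show that the limit tori fill it.

**Lemma 4.2:** *The map $F$ carries Lebesgue measure on $\mathbb T^k\times S$ to Lebesgue measure on $\bar M$. In particular, $F(\mathbb T^k\times S)$ has full measure.*

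*Proof:* Let $\phi\ge0$ be a continuous function on $\bar M$ with compact support $W$. By Fatou's lemma,
$$\int\phi\circ F\le\liminf\int\phi\circ F_j=\int\phi.$$

For the reverse inequality, let $j$ be so large that $W\subset C_j$, and put
$$\Omega_j=(\mathbb T^k\times S_j)\cap F_{j-1}^{-1}(W).$$
Then $|\Omega_j|\le|W|$. From (5) and $|Q_j\setminus S_j|\le 2^{1-j}$ we get $|W\setminus F_{j-1}(\Omega_j)|\le3\cdot2^{-j}$. If $m$ is a modulus of continuity of $\phi$, then (7) yields
$$\int\phi\circ F\ \ge\ \int_{\Omega_j}\phi\circ F_{j-1}-|W|\,m(2\epsilon_j)\ \ge\ \int\phi-3\cdot2^{-j}\max\phi-|W|\,m(2\epsilon_j).$$
Letting $j\to\infty$ proves the first statement. The set $F(\mathbb T^k\times S)$ is $\sigma$-compact and its complement has empty preimage, so the complement is a null set. **q.e.d.**

Lemmas 4.1 and 4.2 show that the quasi-periodic tori fill almost all of every level set of $H$. Theorem A follows by Fubini's theorem.

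*Proof of the Corollary:* Consider the tori with $\xi\in S_1$ and energy in $[0,1]$. Their union has positive measure by Lemma 4.2, because $|S_1|\ge|Q_1|-1>0$. The set $Q_1$ does not depend on $\delta$ or $K_1$. Hence by (7) these tori lie in a fixed compact set $W\subset M$, as soon as $\delta\le1$ and $K_1$ is large.

Apply a coordinate change from $GL(n,\mathbb Z)$ which turns $E$ into the sum of the $n$ action variables. Then translate the actions so that all of them are positive on $W$, and identify them with the functions $\pi(x_i^2+y_i^2)$ on $\mathbb R^{2n}$. Up to a constant, $E$ is now the harmonic oscillator.

Let $\chi$ be a fixed cutoff function which equals $1$ near $W$ and has compact support in the region of positive actions. The Hamiltonian $E+\chi\cdot(H-E)$ has the tori just described. By the Cauchy estimates it tends to $E$ in $C^\infty$ as $\delta\to0$, provided that $K_1$ contains a complex neighborhood of the support of $\chi$. **q.e.d.**

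## 5. Upper bounds

In this section $(M,\omega)$ is an exact symplectic manifold of dimension $2n\ge4$. The map $e:\mathbb T^k\to M$, $k\geq 1$, is a quasi-periodic torus with frequency vector $\nu$ for a smooth Hamiltonian $H$. Theorem B consists of the following two propositions.

**Proposition 5.1:** $k\le2n-2$.

*Proof:* The torus contains a dense orbit and no equilibrium. So it lies in the regular part of a level set of $H$, and $k\le2n-1$. If equality holds, then by invariance of domain $\Sigma=e(\mathbb T^k)$ is a smooth closed hypersurface. It carries a flow invariant volume form $\mu$ with $\iota_{X_H}\mu=\omega^{n-1}|_\Sigma$.

Approximate the first component of $e^{-1}:\Sigma\to\mathbb T^k$ uniformly by a smooth circle valued function, and let $\eta$ be the differential of this function. The time averages of $\eta(X_H)$ converge uniformly to $\nu_1\ne0$. Hence
$$\nu_1\int_\Sigma\mu=\int_\Sigma\eta(X_H)\,\mu=\int_\Sigma\eta\wedge\omega^{n-1}.$$
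The last integral vanishes, since $\eta$ is closed and $\omega^{n-1}$ is exact. This is a contradiction. **q.e.d.**

**Proposition 5.2:** *If $e$ is Hölder continuous with an exponent $\beta>\frac{n+1}{n+2}$, then $k\le n$.*

*Proof:* Embed $M$ in a euclidean space and fix a smooth retraction of a neighborhood onto $M$. For small $\epsilon=2^{-j}$, mollify $e$ at scale $\epsilon$ and apply the retraction. The resulting maps $e_\epsilon:\mathbb T^k\to M$ satisfy
$$|e_\epsilon-e|=O(\epsilon^\beta),\qquad|De_\epsilon|=O(\epsilon^{\beta-1}).$$
Suppose that two smooth maps $f,f'$ into a fixed compact subset of $M$ are at distance $O(\epsilon^\beta)$ and have derivatives $O(\epsilon^{\beta-1})$. The homotopy formula for the retracted linear homotopy gives
$$f^*\omega-f'^*\omega=d\eta,\qquad|\eta|=O(\epsilon^{2\beta-1}).\tag{8}$$

Apply (8) to $e_\epsilon$ and $e_{\epsilon/2}$ and sum over the scales, using $\beta>1/2$. The forms $e_\epsilon^*\omega$ converge as distributions to a limit $\sigma$, and
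$$e_\epsilon^*\omega=\sigma+d\eta_\epsilon$$
with continuous $1$-forms $\eta_\epsilon$ of size $O(\epsilon^{2\beta-1})$.

Next fix $t$ and apply (8) to $\varphi_H^t\circ e_\epsilon$ and $e_\epsilon(\cdot+t\nu)$. As $\varphi_H^t$ is symplectic, it follows that $\sigma$ is invariant under translation by $t\nu$. These translations are dense, so $\sigma$ has constant coefficients. It is a limit of exact forms, and hence $\sigma=0$.

Assume now that $k>n$, and let $\Delta\subset\mathbb T^k$ be a smoothly embedded closed $(n+1)$-ball. The map $e^{-1}:e(\partial\Delta)\to\partial\Delta\cong S^n$ can be uniformly approximated by a smooth map $\Phi$ defined near $e(\partial\Delta)$. For small $\epsilon$, the map $\Phi\circ e_\epsilon$ has degree one on $\partial\Delta$. Pull back by $\Phi$ a volume form of total mass one and multiply by a cutoff function. This gives an $n$-form $\lambda$ on $M$ which is closed near $e(\partial\Delta)$ and satisfies $\int_{\partial\Delta}e_\epsilon^*\lambda=1$.

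Wedge product with $\omega$ is a pointwise isomorphism from $(n-1)$-forms to $(n+1)$-forms. So $d\lambda=\omega\wedge\gamma$ for a smooth form $\gamma$ which vanishes near $e(\partial\Delta)$. By Stokes's theorem,
$$1=\int_\Delta e_\epsilon^*\omega\wedge e_\epsilon^*\gamma=\int_\Delta\eta_\epsilon\wedge e_\epsilon^*d\gamma=O\big(\epsilon^{\,2\beta-1+n(\beta-1)}\big).$$
The second equality is justified by mollifying $\eta_\epsilon$ on $\mathbb T^k$, since both $\eta_\epsilon$ and $d\eta_\epsilon$ are continuous. The exponent equals $(n+2)\beta-(n+1)>0$, and letting $\epsilon\to0$ gives a contradiction. **q.e.d.**
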